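\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\RP{{\mathbb R}{\mathrm P}}
\def\Fr{\operatorname{Fr}}
\def\cl{\operatorname{cl}}
\def\interior{\operatorname{int}}
\def\PGL{\operatorname{PGL}}
\def\rank{\operatorname{rank}}
\def\gap{\vspace{.3cm}\noindent}

\begin{document}
\title{Strictly-convex 3-manifolds are tame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose $M=\Omega/\Gamma$ is a properly convex projective $3$-manifold, and $\Omega$ is strictly convex or $C^1$. If $\pi_1M$ is finitely generated, then $M$ is homeomorphic to the interior of a compact manifold. Thus Marden's tameness conjecture holds in strictly convex projective geometry. Nothing is assumed about volume, parabolics, or Gromov hyperbolicity of $\Omega$.

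If, in addition, $M$ is orientable, then it is homeomorphic to a complete hyperbolic manifold, and $\pi_1M$ determines $M$ up to finitely many topological possibilities.
\end{abstract}
\maketitle

A {\em properly convex $n$-manifold} is the quotient $M=\Omega/\Gamma$ of a properly convex open set $\Omega\subset\RP^n$ by a discrete torsion-free group $\Gamma\subset\PGL(n+1,\RR)$. Cooper and Tillmann \cite{CT} show that, for many groups $G$, the holonomies of such manifolds with fundamental group $G$ form a closed set. They identify the topology of the manifolds in this set when the ends are generalized cusps. For other ends, the first question is whether the manifold is {\em tame}, that is, homeomorphic to the interior of a compact manifold.

There are $3$-manifolds covered by $\RR^3$, with finitely generated fundamental group, that are not tame \cite{ST}. Marden \cite{Mar} conjectured that a hyperbolic $3$-manifold with finitely generated fundamental group is tame. This was proved for freely indecomposable groups by Bonahon \cite{Bon}, and in general by Agol \cite{Agol} and by Calegari and Gabai \cite{CG}; see also \cite{Soma}. It holds in pinched negative curvature \cite{Agol,Bow}, and is false in dimension four \cite{KP}. In convex projective geometry tameness is known under hypotheses that control the ends: strict convexity with finite volume \cite{CLT}, geometrical finiteness \cite{CM}, or convex cocompactness \cite{DGK}.

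The domain $\Omega$ is {\em strictly convex} if its frontier $\Fr\Omega$ contains no segment, and is $C^1$ if each point of $\Fr\Omega$ lies in a unique supporting hyperplane.

\begin{theorem}\label{tame}
Suppose $M=\Omega/\Gamma$ is a properly convex $3$-manifold, and $\Omega$ is strictly convex or $C^1$. Suppose $\pi_1M$ is finitely generated.

Then $M$ is tame.
\end{theorem}

When $\Omega$ is an ellipsoid this is the theorem of Agol and Calegari--Gabai.

\begin{corollary}\label{hyp}
Suppose $M$ is as in (\ref{tame}) and orientable. Then $M$ is homeomorphic to a complete hyperbolic $3$-manifold. Moreover, only finitely many such $M$, up to homeomorphism, have a given fundamental group.
\end{corollary}

The proofs in negative curvature bound the area of certain surfaces by the Gauss--Bonnet theorem. The Hilbert metric on $\Omega$ is Riemannian only for an ellipsoid, and a strictly convex domain need not be Gromov hyperbolic \cite{Ben}. Here the area bound is replaced by the {\em star estimate} (\ref{star}), which is a statement in plane topology. We do not know whether (\ref{tame}) holds for all properly convex domains.

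{\em Sketch Proof}.
By a theorem of Tucker it is enough to show that $\pi_1(M\setminus\eta)$ is finitely generated for large graphs $\eta$ with straight edges. Suppose not. Then a large compact set carries a proper subgroup of $\pi_1(M\setminus\eta)$. Take the corresponding cover and fill in one copy of $\eta$, leaving the other copies missing. The result is not convex, so some segment with ends near the filled copy almost touches a missing copy. After passing to further covers there is a closed surface $T$, of genus at most the rank of $\Gamma$, that is pinched at a point $t$ between this segment and the missing edge.

Because of the pinch, a generic plane through $t$ meets the universal cover of $T$ in an unbounded curve. Many planes give a star of many rays. The point $t$ is far from the filled copy, and this prevents $T$ from having short essential loops at $t$, apart from a parabolic subgroup that is dealt with separately. Strict convexity then implies that the star is disjoint from each of its translates, once two rays are discarded from each. The star estimate bounds the number of rays in terms of the genus, which is a contradiction.\qed

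\gap
Filling in one copy of a drilled link in a cover, and then passing to a further cover to control genus, are ideas of Agol \cite{Agol}, Calegari--Gabai \cite{CG} and Soma \cite{Soma}; they build on the end reductions of \cite{BT}. The proof of (\ref{wrap}) is a relative version of the construction in \cite{CG,Soma}. Two-convexity and its Lefschetz property (\ref{lef}) are adapted from Gromov \cite{Gro}; see also \cite{PP}. The star estimate rests on the projection complexes of \cite{BBF,BBFS}. We use the tameness of covers of compact $3$-manifolds, which depends on the hyperbolic theorem, so this paper does not give an independent proof of that theorem.

Throughout, $\Omega$ is a bounded convex open subset of a fixed affine patch $\RR^3$. Polyhedra are made of straight simplices, and submanifolds are polyhedral.

\section{Two-convex manifolds}

A {\em straight graph} in a projective manifold is a closed subset that is a locally finite union of segments. It is {\em balanced} if, for each of its points $x$, every closed half-ball centered at $x$ contains an initial part of some edge leaving $x$. This holds automatically at an interior point of a segment.

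\begin{definition}\label{twoconvex}
A connected $3$-manifold $Y$ with a local homeomorphism $p:Y\to M$ is {\em two-convex over $M$} if
\begin{enumerate}
\item there is a straight graph $\Theta\subset M$ such that $p$ restricts to a covering map over $M\setminus\Theta$, and over each open edge of $\Theta$ with non-empty preimage;
\item if $H\subset M$ is a small closed half-ball with center $x$, then every lift of $H\setminus\{x\}$ to $Y$ extends over $x$.
\end{enumerate}
\end{definition}

A cover of a two-convex manifold is two-convex, and the universal cover is two-convex over $\Omega$.

Suppose $\Lambda\subset Y$ is a straight graph and $V$ is a connected open neighborhood of $\Lambda$. The cover of $Y\setminus\Lambda$ given by the image of $\pi_1(V\setminus\Lambda)$ contains a preferred copy of $V\setminus\Lambda$. Gluing in $V$ along this copy gives a manifold $Y(V)$, with a local homeomorphism to $Y$ under which each point of $\Lambda$ has exactly one preimage.

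\begin{lemma}\label{fill}
Suppose $Y$ is two-convex over $M$, and $\Lambda$ is balanced, and $p(\Lambda)$ is contained in a straight graph. Then $Y\setminus\Lambda$ and $Y(V)$ are two-convex over $M$.
\end{lemma}
\begin{proof}
For (1), enlarge and subdivide $\Theta$ so that $\Lambda$ is a union of lifts of vertices and open edges. For (2), take a lift of $H\setminus\{x\}$. Its projection to $Y$ extends over $x$, with some value $y$. If $y\notin\Lambda$ then the lift extends, because the map to $Y$ is a covering near $y$. If $y\in\Lambda$ then the projection contains an initial part of an edge at $y$, since $\Lambda$ is balanced. This is impossible for $Y\setminus\Lambda$. For $Y(V)$ it forces the lift to lie in the preferred copy of $V$ near $x$, so it extends.
\end{proof}

A {\em sheet over $A$} is a component of $p^{-1}A$.

\begin{lemma}\label{lef}
Suppose $p:U\to\Omega$ is two-convex and $U$ is simply connected. Then every sheet over a convex open set $A\subset\Omega$ is contractible. In particular $U$ is contractible. If $P$ is a plane that contains no vertex of $\Theta$, then every sheet over $P\cap\Omega$ is simply connected.
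\end{lemma}
\begin{proof}
Let $f:\Omega\to\RR$ be smooth and proper with positive definite Hessian. Call a point {\em critical} if it is the minimum of $f$, a vertex of $\Theta$, or the minimum of $f$ on an open edge. After a perturbation these points have distinct values, and no edge is tangent to a level surface at a vertex. By (\ref{twoconvex})(1), isotopies of $\Omega$ that preserve the edges and vertices of $\Theta$ lift to $U$. Hence $U_s=p^{-1}\{f<s\}$ changes only when $s$ passes a critical value. Just above the minimum it is a disjoint union of balls.

Let $x$ be another critical point and $D$ a small ball centered at $x$. The tangent plane to the level surface divides $D$ into a lower open half and an upper closed half. Up to homotopy, passing the value $f(x)$ attaches $p^{-1}D$ along the preimage of the lower half. Radii of $D$ lift, except possibly at $x$. So a sheet over $D$ that contains a point over $x$ is a copy of $D$, and contributes nothing.

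Every other sheet is $S\times(0,1]$, where $S$ is a surface over $\partial D$. Let $S_-\subset S$ be the part over the lower hemisphere. A compact component of $S\setminus S_-$ would be a lift of the closed upper hemisphere, which is excluded by (\ref{twoconvex})(2). Therefore the surface $S$ is obtained from $S_-$, up to homotopy, by attaching $1$-cells.

Thus $U$ is homotopy equivalent to a graph, and each $U_s$ to a subgraph. The graph is a tree, so the components of $U_s$ are contractible. Given a compact subset of $A$, one may choose $f$ so that some sublevel set contains it and lies in $A$. This proves the first claim. For the last, every compact subset of $P\cap\Omega$ has a thin convex neighborhood that deformation retracts into $P$, preserving the edges of $\Theta$ and their complement.
\end{proof}

\begin{lemma}[separation]\label{sep}
Suppose $U$ is as in (\ref{lef}), and $A_0\subset A\subset\Omega$ are convex, with $A_0$ compact and $A$ open. Suppose $x,y\in p^{-1}A_0$ lie in different sheets over $A$. Then there is an open half-space $H\supset A_0$ such that $x$ and $y$ lie in different sheets over $H\cap\Omega$.
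\end{lemma}
\begin{proof}
Choose $f$ as above with $A_0\subset\{f<0\}\subset A$. There is a critical point $e$ such that $x$ and $y$ lie in different sheets over $A_1=\{f<f(e)\}$, but in one sheet over every larger sublevel set. Let $H\supset A_1$ be the open half-space bounded by the tangent plane at $e$. If $A_2$ is a convex set obtained by pushing the frontier of $A_1$ slightly outward in a small neighborhood of $e$, then some path $\alpha$ over $A_2$ joins $x$ to $y$.

Suppose a path $\alpha'$ over $H$ joins $y$ to $x$. Let $A_1'$ be the convex hull of $A_1$ and a small open neighborhood of $p(\alpha')$. Since $p(\alpha')$ is a compact subset of $H$, the sets $A_1$ and $A_1'$ agree near $e$. So we may choose $A_2$ such that $A_2'=A_1'\cup A_2$ is convex, and such that excision gives
$$H_1(p^{-1}A_2,\,p^{-1}A_1)\cong H_1(p^{-1}A_2',\,p^{-1}A_1').$$
The class of $\alpha$ is not zero on the left, because its ends lie in different sheets over $A_1$. On the right it is represented by the loop $\alpha\alpha'$, so it is zero by (\ref{lef}). This is a contradiction.
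\end{proof}

\section{Star Estimate}

We use the following result of Bestvina, Bromberg, Fujiwara and Sisto; see \cite{BBFS}, Sections 2 and 3 and Theorem 4.1. Suppose a group acts on a set $\mathcal O$. Suppose there is an equivariant family of symmetric functions $d_x:(\mathcal O\setminus\{x\})^2\to[0,\infty)$, for $x\in\mathcal O$, that satisfy the triangle inequality, and a constant $\theta$ such that for distinct $x,y,z$
$$d_x(y,y)\le\theta,\qquad \min\{d_x(y,z),d_y(x,z)\}\le\theta,\qquad \#\{w:\ d_w(y,z)>\theta\}<\infty.$$
Then any two points $y,z$ are joined by a {\em standard path} $[y,z]$ in the complete graph on $\mathcal O$. These paths are equivariant, and $[z,y]$ is the reverse of $[y,z]$, and there is $K=K(\theta)\ge\theta$ such that
\begin{enumerate}
\item[(a)] if $uv$ is an edge of a standard path, then $d_x(u,v)\le K$ for all $x\ne u,v$;
\item[(b)] $[x,z]$ consists of an initial part of $[x,y]$, a final part of $[y,z]$, and at most two other vertices; so the $1$-cycle $[x,y]+[y,z]+[z,x]$ has at most nine edges.
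\end{enumerate}

\begin{lemma}[star estimate]\label{star}
There is a constant $c$ with the following property. Suppose $T$ is a closed orientable surface of genus $h\ge1$, and $r_1,\dots,r_N$ are properly embedded rays in the universal cover $\widetilde T$ that start at one point $t$. Suppose that
\begin{enumerate}
\item[(S1)] if $1\ne\gamma\in\pi_1T$ then, after discarding at most two of the rays $r_j$ and at most two of the rays $\gamma r_j$, every remaining $r_j$ is disjoint from every remaining $\gamma r_k$;
\item[(S2)] any two points in the orbit of $t$ are joined by a polygonal path $\alpha$ such that, for all but finitely many $\gamma\in\pi_1T$, the path $\gamma\alpha$ meets at most four of the $r_j$.
\end{enumerate}
Then $N\le c\cdot h$.
\end{lemma}
\begin{proof}
Let $K=K(4)$ and $c=324K$, and suppose $N>ch$. Let $\mathcal O$ be the orbit of $t$. The {\em rays of $x=\gamma t$} are the $\gamma r_j$. Define $d_x(y,z)$ to be the least number of rays of $x$ met by a path in $\widetilde T$ from $y$ to $z$. It is symmetric and satisfies the triangle inequality.

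Given $x\ne y$, let $R_x\ni x$ and $R_y\ni y$ be the disjoint unions of rays provided by (S1). Then $d_x(y,y)\le2$. Follow a path from $z$ until it first meets $R_x\cup R_y$. If it meets $R_y$, continue in $R_y$ to $y$; this shows $d_x(y,z)\le2$. Otherwise $d_y(x,z)\le2$. The finiteness condition is (S2). Thus standard paths exist, with $\theta=4$.

Triangulate $T$ with one vertex, at the image of $t$, and $4h-2$ oriented triangles. Choose a lift of each triangle and replace its sides by standard paths. This gives $1$-cycles $Z_k$, each with at most nine edges. Every edge has total coefficient zero in the locally finite sum $\sum_{k,\gamma}\gamma Z_k$. Realize the edges equivariantly by paths in $\widetilde T\cong\RR^2$ as in (S2), and let $\omega(Z)$ be the winding number of a cycle $Z$ about a generic point $w$. Then
$$\sum_{k,\gamma}\omega(\gamma Z_k)=1.$$
Indeed this holds for the boundaries of the original triangles, and replacing a side by another path changes the two adjacent terms by opposite amounts.

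By (S2) and (a), after rerouting finitely many of the edges that occur in the cycles $\gamma Z_k$, each such edge that is not incident to $t$ meets at most $K$ of the rays $r_j$. This does not change the sum, because every edge has total coefficient zero. These edges miss a neighborhood of $t$, and we take $w$ in that neighborhood.

A cycle made of such edges that misses one of the rays has $\omega=0$. This applies to each $\gamma Z_k$ that does not have $t$ as a vertex, since $9K<N$. At most $9(4h-2)$ of the cycles have $t$ as a vertex. In their sum the edges incident to $t$ cancel, and at most $81(4h-2)$ edges remain. Since $81(4h-2)K<N$, this sum also misses a ray. Hence $\sum\omega(\gamma Z_k)=0$, which is a contradiction.
\end{proof}

\section{Pinched surfaces}

Two theorems about $3$-manifolds are needed. Tucker \cite{Tuc} proved that a connected $P^2$-irreducible $3$-manifold is obtained from a compact manifold by deleting a closed subset of the boundary if and only if, for every compact polyhedron, each component of the complement has finitely generated fundamental group. The second is Simon's conjecture \cite{Sim}, which Long and Reid deduced from hyperbolic tameness, see \cite{Can}(9.2): if a cover of a compact irreducible $3$-manifold has finitely generated fundamental group, then its interior is tame. We also use that aspherical $3$-manifolds are irreducible, and that finitely generated $3$-manifold groups are finitely presented \cite{Sco}.

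\begin{lemma}\label{core}
Suppose $W$ is a compact orientable irreducible $3$-manifold and $\Delta\subset\partial W$ is a disc. Suppose $\widehat W$ is a cover with finitely generated fundamental group, and $\widehat\Delta$ is a lift of $\Delta$. Then every compact subset of $V=\interior\widehat W\cup\interior\widehat\Delta$ has a neighborhood $C$ in $V$ that is a compact submanifold, and for which $C\hookrightarrow\widehat W$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
The cover of the double $W\cup_\Delta W$ with group $\pi_1\widehat W*\pi_1\widehat W$ has tame interior. This interior consists of the double of $V$, together with simply connected pieces attached along planes. So if $J\subset V$ is a compact polyhedron, each component of the double of $V\setminus J$ has finitely generated fundamental group. Every component of $V\setminus J$ is a retract of one of these. By Tucker's theorem $V$ is a compact manifold with part of its boundary deleted, and the result follows.
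\end{proof}

For the rest of this section $M$ is orientable, $\Gamma\ne1$ is finitely generated, and $Y\to M$ is two-convex and induces an isomorphism of fundamental groups. Moreover $\eta\subset\Lambda_0\subset Y$ are compact connected balanced graphs, and $\pi_1\eta\to\Gamma$ is onto.

A {\em wedge} is a {\em closed} subset $\tau\subset Y\setminus\eta$ that projects homeomorphically onto a tetrahedron with one closed edge deleted, and that meets $\Lambda_0$ exactly in the opposite edge. Its {\em waist} is the parallelogram midway between these two edges, in an affine chart. The waist divides $\tau$ into a compact {\em near half} and a non-compact {\em far half}.

\begin{proposition}[wrapping]\label{wrap}
Suppose $\tau$ is a wedge. Then there is a local homeomorphism $Y'\to Y$ that induces an isomorphism of fundamental groups, such that $Y'$ is two-convex over $M$ and $\Lambda_0\cup\tau$ lifts to $Y'$. Identify this set with its lift. Then there is a closed connected surface $T\subset Y'\setminus\Lambda_0$ such that
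\begin{enumerate}
\item $T$ is orientable and $1\le\operatorname{genus}(T)\le\rank\Gamma$;
\item $T\cap\tau$ is the waist of $\tau$;
\item $T$ is $\pi_1$-injective in $Y'\setminus\eta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\sigma\subset\tau$ be the half-open segment that joins the midpoints of the two special edges. Then $\Lambda=\Lambda_0\cup\sigma$ is a balanced graph in $Y$. Since $\tau$ is a thickening of $\sigma$, the inclusion of $Y_0=Y\setminus(\Lambda_0\cup\tau)$ in $Y\setminus\Lambda$ is a homotopy equivalence.

Finitely many singular discs in $Y$ kill the kernel of $\pi_1\Lambda_0\to\Gamma$. Slide them along $\tau$ until they miss the far half. Thus there is a compact connected submanifold $W$ with $\Lambda_0\subset\interior W$, in which this kernel dies, and such that $W\cap\tau$ is the near half and $\partial W\cap\tau$ is the waist.

If $\partial W\setminus\tau$ is compressible in $Y_0$, either add a $2$-handle to $W$, or cut $W$ along a disc and keep the component that contains $\Lambda_0$. The first replaces $\pi_1W$ by a quotient and the second by a free factor, so the kernel still dies. After finitely many steps $\partial W\setminus\tau$ is incompressible in $Y_0$. Add to $W$ the relatively compact components of its complement. By (\ref{lef}) $Y$ is aspherical, so now $W$ is irreducible.

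Let $V$ be an open regular neighborhood of $W\cup\tau$. By incompressibility $\pi_1(V\setminus\Lambda)$ injects into $\pi_1(Y\setminus\Lambda)$, so $\pi_1Y(V)=\pi_1W$ by van Kampen's theorem. The image of $\pi_1\Lambda_0$ in this group is a copy of $\Gamma$. Let $Y'$ be the corresponding cover of $Y(V)$. It is two-convex by (\ref{fill}), and $\Lambda_0\cup\tau$ lifts to it.

The preimage $\widehat W\subset Y'$ of $W$ is connected and has fundamental group $\Gamma$. Apply (\ref{core}) with $\Delta$ a disc neighborhood of the waist. This gives a compact neighborhood $C$, in $\widehat W$, of the union of $\Lambda_0$ and the near half, and $C\hookrightarrow Y'$ is a homotopy equivalence. Let $T$ be the component of $\partial C$ that contains the waist. Then (2) holds. The surface $T$ is not a sphere because $C$ is aspherical and $\Gamma\ne1$, and its genus is at most $b_1(C)\le\rank\Gamma$.

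It remains to show that $\partial C$ is incompressible in $Y'\setminus\eta$. A compressing disc in $C\setminus\eta$ would put the image of $\pi_1\eta$ in a proper free factor of $\Gamma$. The boundary of a compressing disc outside $C$ is null-homotopic in $C$, so it also bounds a disc in $C$. The two discs form a sphere, which bounds a ball in $Y'$. This ball contains a piece of $C$ that carries a non-trivial free factor of $\Gamma$, which is impossible.
\end{proof}

Let $U$ be the universal cover of $Y'\setminus\eta$. By (\ref{fill}) the developing map $p:U\to\Omega$ is two-convex; we may assume its graph $\Theta$ contains the image of every lift of $\Lambda_0$. Fix a lift of $\tau$ to $U$ and an interior point $t$ of its waist. By (\ref{wrap})(3) the component $\widetilde T\ni t$ of the preimage of $T$ is the universal cover of $T$. A plane through $p(t)$ is {\em generic} if it contains no vertex of $\Theta$, and no image of a vertex of a lift of $T$, and is parallel to no edge of $\Theta$. We choose $t$ so that such planes are dense among the planes through $p(t)$.

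\begin{lemma}\label{line}
Suppose $P$ is a generic plane through $p(t)$ that crosses both special edges of the tetrahedron $\cl p(\tau)$. Then the component $\lambda$ of $\widetilde T\cap p^{-1}P$ that contains $t$ is a properly embedded line.
\end{lemma}
\begin{proof}
Otherwise $\lambda$ is a circle. It bounds a disc $D'\subset\widetilde T$ and, by (\ref{lef}), a disc $D\subset p^{-1}P$. Let $b$ be the point where $p^{-1}P$ meets the edge of $\tau$ that lies over $\Lambda_0$. The segment in $\tau\cap p^{-1}P$ from $b$ towards the deleted edge is a proper ray in $U$. It crosses $\lambda$ exactly once, in the waist. Hence $b\in D$.

Now project to the universal cover $\widetilde Y'$. Choose an affine function that vanishes on $P$. The preimage of $\Lambda_0$ is balanced, so it contains a bi-infinite edge path through the image of $b$ on which this function is strictly increasing. The path is proper because $\Theta$ is locally finite. It misses the image of $D'$, and crosses the preimage of $P$ only once. The map from $D$ to $P$ is an immersion, so all intersections of the path with $D$ have the same sign. Thus the sphere $D\cup D'$ has non-zero intersection number with a proper line in $\widetilde Y'$. But $\widetilde Y'$ is contractible.
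\end{proof}

\section{Ends of strictly-convex manifolds}

Strict convexity of $\Omega$ enters through two facts. Closures and diameters refer to the affine patch.
\begin{enumerate}
\item[(C1)] Every sequence of distinct elements of $\Gamma$ has a subsequence for which there are $x_\pm\in\Fr\Omega$ such that the maps converge to the constant $x_+$, locally uniformly on $\cl\Omega\setminus\{x_-\}$.
\item[(C2)] Given $\delta>0$ there is a compact convex $B\subset\Omega$ such that $\cl\Omega\setminus H$ has diameter less than $\delta$ for every open half-space $H\supset B$.
\end{enumerate}
For (C1), a limit of the normalized matrices has kernel disjoint from $\Omega$, and maps $\Omega$ onto a convex subset of $\Fr\Omega$. If (C2) fails, then a limit of segments in the sets $\cl\Omega\setminus H$ is a segment in $\Fr\Omega$.

By (C1), $\Gamma$ is a convergence group on $\cl\Omega$; see \cite{Tuk}. So each subgroup acts properly on the complement of its limit set. If that limit set has more than one point, then the subgroup contains a {\em hyperbolic} element. Such an element has an attracting and a repelling fixed point, and translates along the {\em axis} joining them. We also use that a Hilbert metric neighborhood of a convex set is convex \cite{CLT}.

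\begin{proposition}\label{fg}
Suppose $M=\Omega/\Gamma$ is an orientable strictly convex $3$-manifold and $\Gamma\ne1$ is finitely generated. Suppose $L\subset M$ is a compact connected triangulated $3$-dimensional submanifold, and $\pi_1L\to\Gamma$ is onto. Suppose $\eta$ is a compact connected balanced graph that contains the $1$-skeleton of $L$, and its preimage $\tilde\eta\subset\Omega$ lies in the convex hull of the interior of the preimage $\widetilde L$ of $L$.

Then $\pi_1(M\setminus\eta)$ is finitely generated.
\end{proposition}
\begin{proof}
Suppose not. Exhaust $M$ by the interiors $V_i\supset L\cup\eta$ of compact connected submanifolds, such that the kernel of $\pi_1V_i\to\Gamma$ dies in $V_{i+1}$. Form $M(V_{i+1})$ using the graph $\eta$, and let $p:X_i\to\Omega$ be its universal cover with the developing map. It is two-convex, with $\Theta=\tilde\eta$. The image of $\pi_1V_i$ in the deck group is a copy of $\Gamma$, and we set $Y_i=X_i/\Gamma$. Over the preimage $\widetilde V_i\subset\Omega$ of $V_i$ there is a $\Gamma$-equivariant section $s:\widetilde V_i\to X_i$.

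The map $p$ is not a homeomorphism. Otherwise $M(V_{i+1})\to M$ is a covering with one point over each point of $\eta$, and then $\pi_1(V_{i+1}\setminus\eta)\to\pi_1(M\setminus\eta)$ is onto.

\gap
{\bf Step 1. The first contact.} A segment $[a,b]$ with $a,b\in\interior\widetilde L$ is {\em good} if it lifts to a path from $s(a)$ to $s(b)$. This is an open condition.

Suppose all generic segments are good. Then the boundary of a generic triangle with vertices in $\interior\widetilde L$ lifts. By (\ref{lef}) the lift bounds a disc over the plane of the triangle, and this disc is a lift of the triangle. So the boundary of a generic tetrahedron lifts to a sphere. Since $X_i$ is contractible, the sphere bounds a compact region, which is a lift of the tetrahedron. For a fixed generic $a$, such tetrahedra with a vertex at $a$ cover the convex hull of $\interior\widetilde L$, and this hull contains $\tilde\eta$. Hence every segment in $\Omega$ that starts at $a$ has a lift that starts at $s(a)$. This gives a section of $p$ over all of $\Omega$, so $p$ is a homeomorphism, which is false.

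Thus some generic $[a,b]$ is not good. Keep $a$ fixed, and move the other end from $a$ to $b$ along a generic path in $\interior\widetilde L$. Let $\beta_*$ be the first segment that is not good. It must meet $\tilde\eta$, since $p$ is a covering elsewhere. By general position it does so only once, crossing the interior of an edge $\ell$ at a point $z_i$, and its ends are interior to $3$-simplices of $\widetilde L$.

Let $D_i\subset\widetilde V_i$ be a small ball about $z_i$. The lifts of the good segments just before $\beta_*$ pass through a single sheet $E_i$ over $D_i$. It is not a copy of $D_i$, for otherwise $\beta_*$ would be good. So $E_i$ covers $D_i\setminus\ell$. If $A$ is convex and open, and $D_i\subset A\subset\widetilde V_i$, then $s(A)$ is a sheet over $A$. Therefore
\begin{equation}\label{far}
\text{the sheet over $A$ that contains $E_i$ is disjoint from $s(\widetilde V_i)$.}\tag{$*$}
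\end{equation}
After translating by $\Gamma$ and taking a subsequence, $z_i\to z\in\Omega$ and the $D_i$ lie in a fixed compact set.

\gap
{\bf Step 2. Short loops.} For $g\in\Gamma$ let $R_i(g)$ be the infimum of the radii of the Hilbert balls about $z$ over which $E_i$ and $gE_i$ lie in one sheet. After taking a subsequence, for each $g$ the sequence $R_i(g)$ is either bounded or tends to infinity. The elements for which it is bounded form a subgroup $\Gamma_\infty$.

We claim that $\Gamma_\infty$ contains no hyperbolic element $g$. Otherwise choose a closed ball $B_0$ about $z$, whose interior meets the axis of $g$, and over which $E_i$ and $gE_i$ lie in one sheet for all $i$. Let $A\supset B_0$ be an open metric neighborhood of the axis. Its image in $M$ is relatively compact, so we may fix $i$ with $A\subset\widetilde V_i$. Choose $x\in E_i$ and a path $\alpha$ in $X_i$ from $x$ to $s(z)$.

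By (\ref{far}) and (\ref{sep}), for each $n$ there is an open half-space $H_n$, containing $g^kB_0$ for $|k|\le n$, over which $x$ and $s(z)$ lie in different sheets. These sheets contain $g^{\pm n}x$ and $g^{\pm n}s(z)$ respectively. So both paths $g^{\pm n}p(\alpha)$ meet the plane $\partial H_n$. As $n\to\infty$ these paths converge to the two ends of the axis. Hence $\partial H_n$ meets $B_0$ for large $n$. This contradiction proves the claim.

\gap
{\bf Step 3. The planes.} By the claim $\Gamma_\infty$ has at most one limit point. Choose a plane $P_0$ through $z$, and a compact neighborhood $Q$ of $P_0\cap\cl\Omega$ in $\cl\Omega$ that misses this point. Only finitely many $g\in\Gamma_\infty$ satisfy $gQ\cap Q\ne\emptyset$. Since $\Gamma$ is residually finite, it has a subgroup $\Gamma'$, of finite index $d$, that contains none of these except $1$.

Let $c$ be given by (\ref{star}) and fix $N>c\cdot d\cdot\rank\Gamma$. Choose planes $P_1,\dots,P_N$ through $z$ and close to $P_0$, no three of which contain a common line. No point of $\Fr\Omega$ is on three of them. Call a subset of $\cl\Omega$ {\em small} if it lies within distance $\epsilon$ of a single point of $\Fr\Omega$. For suitable $\epsilon>0$ these planes, and all nearby $N$-tuples of planes, satisfy
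\begin{equation}\label{planes}
P_j\cap\cl\Omega\subset Q\ \text{ for all $j$, and each small set meets at most two of the $P_j$.}\tag{$**$}
\end{equation}

By (C1) there is a finite set $F\subset\Gamma$, containing $1$, such that for every $g\notin F$ there is a small set $S$ with $g(\cl\Omega\setminus S)$ small. By (C2) there is a compact convex $B\subset\Omega$ such that $g^{-1}(\cl\Omega\setminus H)$ is small for all $g\in F$ and all open half-spaces $H\supset B$. We may assume $B$ contains $gD_i$ for all $i$ and all $g\in F$. Let $B^+\supset B$ be an open Hilbert ball.

Now fix $i$ so large that $B^+\subset\widetilde V_i$, and $E_i$ and $gE_i$ lie in different sheets over $B^+$ for all $g\in F\setminus\Gamma_\infty$, and $z_i$ is very close to $z$. Move the planes slightly, keeping (\ref{planes}), so that they pass through $z_i$ and are transverse to $\ell$ and $\beta_*$.

\gap
{\bf Step 4. The star.} Let $\beta$ be a good segment just before $\beta_*$. Use $s$ to regard $V_i$ as a subset of $Y_i$. Let $\Lambda_0\subset Y_i$ be the union of $\eta$, the image of the lift of $\beta$, and the segments that join each end of $\beta$ to the four vertices of the $3$-simplex containing it. This graph is balanced.

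Short subsegments of $\beta$ and $\ell$, centered near $z_i$, span a tetrahedron in $D_i$. Delete its edge on $\ell$, lift the rest to $E_i$ along $\beta$, and project to $Y_i$. The result $\tau$ is closed, because $E_i$ has no point over $\ell$. It misses $V_i$, and $\beta$ meets no other translate of $D_i$ when $D_i$ is small. So $\tau$ is a wedge. If $\beta$ is close enough to $\beta_*$, then each $P_j$ crosses both special edges, and the center of the waist is as close to $z_i$ as we wish.

Apply (\ref{wrap}), and let $U$, $\widetilde T$ and $t$ be as in (\ref{line}), with $t$ near the center of the waist. There are maps
$$U\longrightarrow\widetilde Y'\longrightarrow X_i\longrightarrow\Omega$$
that send $t$ into $E_i$ and are equivariant for the holonomy $\rho:\pi_1T\to\Gamma$. Move the planes slightly once more, so that they are generic planes through the image of $t$. By (\ref{line}) there is a proper ray $r_j\subset\widetilde T$ that starts at $t$ and lies over $P_j$.

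The group $\pi=\rho^{-1}\Gamma'$ is the fundamental group of a cover of $T$ of genus at most $d\cdot\rank\Gamma$. We show that (S1) and (S2) hold for $\pi$. By (\ref{star}) this contradicts the choice of $N$.

For (S1), let $1\ne\gamma\in\pi$ and $g=\rho(\gamma)$. If $1\ne g\in\Gamma_\infty$, then $gQ\cap Q=\emptyset$ and no ray need be discarded. If $g\notin F$, discard $r_j$ when $P_j$ meets $g(\cl\Omega\setminus S)$, and discard $\gamma r_j$ when $P_j$ meets $S$. The two remaining families have disjoint images in $\Omega$.

In the remaining cases $g\in F$, and either $g\notin\Gamma_\infty$ or $g=1$. Then $t$ and $\gamma t$ lie in different sheets of $U$ over $B^+$. If $g\notin\Gamma_\infty$, this already holds for their images in $X_i$. Suppose $g=1$, so that $\gamma$ is a non-trivial deck transformation of $U$ over the complement in $\widetilde Y'$ of the preimage of $\eta$. Consider the sheet of $\widetilde Y'$ over $B^+$ that contains the image of $t$. It is simply connected by (\ref{lef}), and it misses the preimage of $\eta$ by (\ref{far}). So $\gamma$ preserves none of its lifts to $U$, as required.

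By (\ref{sep}) there is now an open half-space $H\supset B$ over which $t$ and $\gamma t$ lie in different sheets. Discard $r_j$ when $P_j$ meets $\cl\Omega\setminus H$, and discard $\gamma r_j$ when $P_j$ meets $g^{-1}(\cl\Omega\setminus H)$. Both sets are small. The remaining rays stay over $H$, so the two families lie in different sheets. This proves (S1).

For (S2), choose a polygonal path $\alpha\subset\widetilde T$ that has only finitely many points over each translate of each $P_j$. By (C1) the image of $\gamma\alpha$ in $\Omega$ is small unless $\rho(\gamma)$ lies in a finite set. So if (S2) fails, then there are infinitely many $\gamma$, all with the same holonomy, for which $\gamma\alpha$ meets the same five rays. Two of these elements, $\gamma\ne\gamma'$, do so at the same five points of $\alpha$. Then $\gamma'\gamma^{-1}r_j$ meets $r_j$ for five values of $j$, which contradicts (S1).
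\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
For every properly convex domain $A$ there is a natural diffeomorphism $\Phi_A:A\to A^*$ onto the dual domain, which depends continuously on $A$; see \cite{Vin}. The dual of a $C^1$ domain is strictly convex, so we may assume $\Omega$ is strictly convex. The manifold $M$ is $P^2$-irreducible, and Tucker's criterion descends from finite covers. So we may assume $M$ is orientable, and also that $\Gamma\ne1$.

If the limit set of $\Gamma$ is one point, then $\Gamma$ contains no hyperbolic element. By Section 5 of \cite{CLT} it preserves a foliation of $\Omega$ by horospheres, and $M$ is the product of a line and a surface. The surface has finitely generated fundamental group, so $M$ is tame.

Suppose next that the limit set spans a line or a plane. This meets $\Omega$ in an invariant properly convex domain $\Omega'$ of dimension $1$ or $2$. Restriction of linear functionals is an equivariant fibration $\Omega^*\to(\Omega')^*$ with open convex fibers. Thus $M$ is a vector bundle over $\Omega'/\Gamma$, and is tame.

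In the remaining case the convex hull of the limit set has non-empty interior $\Omega_0$. For $0<u<1$ let $\Omega_u$ be its open Hilbert neighborhood of radius $u/(1-u)$, and let $\Omega_1=\Omega$. Then $\Omega^*\subset\Omega_u^*$, and the maps $\Phi_{\Omega_u}^{-1}\circ\Phi_\Omega$ descend to an isotopy from the identity of $M$ to an embedding into $M_0=\Omega_0/\Gamma$. By isotopy extension, every compact subset of $M$ is carried into $M_0$ by a diffeomorphism of $M$. Hence, to apply Tucker's theorem, it suffices to show the following. If $L\subset M_0$ is a compact connected $3$-dimensional submanifold that carries $\pi_1M$, then each component of $M\setminus L$ has finitely generated fundamental group.

Triangulate $L$ by straight simplices, and let $o\in\Omega_0$ be a lift of a vertex. Every point of $\Omega_0$ is interior to the convex hull of finitely many points of any given orbit. For each vertex of $L$, join one of its lifts to finitely many points of $\Gamma o$ that surround it in this way. Let $\eta$ be the union of the $1$-skeleton $L^{(1)}$ and the images of these segments. Then $\eta$ is balanced and lies in $M_0$, so $\pi_1(M\setminus\eta)$ is finitely generated by (\ref{fg}).

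This group maps onto $\pi_1(M\setminus L^{(1)})$. The space $M\setminus L^{(1)}$ is obtained by joining the components of $M\setminus L$ and the open $3$-simplices of $L$ along open triangles. Therefore the fundamental group of each component of $M\setminus L$ is a free factor of a finitely generated group, and is finitely generated.
\end{proof}

\begin{proof}[Proof of (\ref{hyp})]
Again we may assume $\Omega$ is strictly convex. By (\ref{tame}) $M$ is the interior of a compact irreducible manifold $N$. If $\Gamma$ has at most two limit points, then it is virtually nilpotent \cite{CLT}, and the proof above shows that $M$ is $\RR^3$, $S^1\times\RR^2$ or $S^1\times S^1\times\RR$. Each of these is hyperbolic. Otherwise $\Gamma$ has no infinite cyclic normal subgroup, so $N$ is not Seifert fibered. A subgroup isomorphic to $\ZZ^2$ contains no hyperbolic element. By the thick-thin decomposition of \cite{CLT} it is carried by a cusp, so it is peripheral. Thus $M$ is hyperbolic by the geometrization theorem of Thurston and Perelman. Finally, only finitely many compact orientable irreducible $3$-manifolds have a given fundamental group \cite{Swa}.
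\end{proof}

\end{document}
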